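\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{lemm}{Lemma}[subsection]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem{nota}[lemm]{Notation}
\newtheorem{rema}[lemm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\def\OO{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
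\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\GG{\mathbb G}
\def\Ht{\widetilde H}

\title{Stability conditions on the K3 category of a trivector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A trivector in ten variables defines a hyperplane section $X$ of $G(3,10)$ and a Debarre--Voisin fourfold $Y$. When $X$ is smooth, its derived category contains a K3 category $\Ku(X)$. We prove that for every smooth $X$ this category has Bridgeland stability conditions with proper moduli spaces, and that $Y$ is one of these moduli spaces. The stability conditions are induced from slope stability on $Y$, through a vanishing theorem on $Y\times Y$. When $Y$ has an elementary divisorial contraction, we deduce that $\Ku(X)$ is the derived category of a twisted K3 surface. In particular both trivectors attached by Han to a general K3 surface $S$ of genus sixteen have K3 category $D^b(S)$.
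\end{abstract}

\section{Introduction}

Let $V$ be a complex vector space of dimension ten and $t\in\bigwedge^3V^\vee$ a nonzero trivector. The subspaces of dimension three and six on which $t$ vanishes form two varieties
\[
X\subset \GG=G(3,V),\qquad Y=DV(t)\subset G(6,V).
\]
We always assume that the twentyfold $X$ is smooth. This holds exactly when $Y$ is smooth of dimension four, and $Y$ is then hyperk\"ahler of type $K3^{[2]}$ (\cite{DV}, \cite[\S2]{BS}). For the trivector $t_1$ of a general K3 surface $S$ of genus $16$, the fourfold $Y$ is $\Hilb^2(S)$ \cite{DHOV,Ob,Han,Meng}. A very general $Y$ is not a moduli space of sheaves on any K3 surface. The expected substitute for the surface is given by the following

\begin{theo*}[{\cite{Fon}, \cite[Cor~4.4]{Kuz}}]
Let $U$ be the tautological subbundle on $\GG$, and $B$ the sum of the twelve Schur powers $\Sigma^{a,b,0}U$ with $a\le4$, $b\le2$. The summands of $B^\vee,B^\vee(1),\dots,B^\vee(9)$ form a full exceptional collection on $\GG$. The admissible subcategory
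\[
\Ku(X)=\langle B^\vee,\dots,B^\vee(8)\rangle^\perp\subset D^b(X)
\]
has Serre functor $[2]$ and the Hochschild homology and cohomology of a K3 surface.
\end{theo*}

Cubic fourfolds and Gushel--Mukai varieties give the two other standard twenty dimensional families of K3 categories (see \cite{MSt}). For them, stability conditions were constructed in \cite{BLMS} and \cite{PPZ} by means of conic fibrations over threefolds, and the variety of lines of a cubic is a moduli space of stable objects \cite{LPZ}. Another construction, for hypersurfaces in projective space, is given in \cite{ALT}. To our knowledge there was no smooth $X$ for which $\Ku(X)$ was known to have a stability condition, or to be the derived category of a twisted K3 surface. We obtain both from the following objects.

\begin{defi*}
For a point $y=[W]$ of $Y$ let $P_y=G(3,W)\subset X$. Denote by $E_y$ the image of $\OO_{P_y}(3)$ by the left adjoint of the inclusion $\Ku(X)\subset D^b(X)$, and by $v$ its class in topological $K$-theory.
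\end{defi*}

These objects were introduced by Akazawa \cite{Aka}, whose work is the closest to ours. With the help of a computer he showed that $v^2=2$ and that $v^\perp$ is Hodge isometric to $H^2(Y,\ZZ)$. We include short proofs of these two facts, so that nothing below relies on a machine.

In Section~2 we compute the groups $\Ext^*(E_y,E_z)$. They form a complex on $Y\times Y$, and in Section~3 we prove a vanishing theorem for this complex. Section~4 uses it to transport slope stability from $Y$ to $\Ku(X)$, and we get our main result.

\begin{theo*}[Th~\ref{thstab}, Th~\ref{thproper}, Th~\ref{thDV}]
Let $X$ be any smooth hyperplane section of $G(3,10)$. Each ample class $H$ on $Y$ defines a Bridgeland stability condition $\sigma_H$ on $\Ku(X)$, with the support property for the full numerical Grothendieck group. Moreover:
\begin{enumerate}[i)]
\item for every stability condition in the connected component of $\sigma_H$, the semistable objects of a given class and phase have a proper good moduli space;
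\item the $\sigma_H$-semistable objects of class $v$ and phase $1$ are exactly the $E_y$. They are stable, and $Y$ is their fine moduli space.
\end{enumerate}
\end{theo*}

In Section~5 we cross a wall and recover a surface.

\begin{theo*}[Th~\ref{thK3}, Cor~\ref{cor16}, Cor~\ref{cor24}]
If $Y$ has a divisorial contraction of relative Picard number one, then $\Ku(X)$ is the derived category of a twisted K3 surface. If $Y\simeq\Hilb^2(S)$, then $\Ku(X)\simeq D^b(S)$. In particular the trivectors $t_1,t_2$ of \cite{Han} attached to a general K3 surface $S$ of genus $16$ satisfy
\[
\Ku(X_{t_1})\simeq D^b(S)\simeq\Ku(X_{t_2}).
\]
\end{theo*}

This also gives the expected equivalence with the twisted K3 surface of degree $6$ of Benedetti--Song, for which \cite{Aka} gave Hodge theoretic evidence.

Several ideas are borrowed. The Ext complex on the square of a moduli space of sheaves was studied by Markman \cite{Mar1,Mar2}. The idea of recovering a K3 category from it by descent is due to Markman--Mehrotra \cite{MM}; see also \cite{Add}. For two dimensional moduli spaces of bundles on a K3 surface, the preservation of tilted hearts is a theorem of Huybrechts \cite{Huy}. Our Bogomolov inequality is a relative of Verbitsky's \cite{Ver}, and we use it as Mumford used the classical one to prove Ramanujam's vanishing theorem \cite{Reid}. A construction of K3 categories with stability conditions by deformation is announced in \cite{BMS}; we do not use it.

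\section{The objects attached to the points of $Y$}

\subsection{A resolution of $\OO_{P_y}$}

Call a weight $\mu=(\mu_1\ge\mu_2\ge\mu_3)$ \emph{allowed} if $\mu_1-\mu_3\le4$ and $\mu_2-\mu_3\le2$. Then $\Sigma^\mu U$ is a summand of $B(-\mu_3)$. We say that the summands of $B(j)$ have \emph{level} $j$.

The space $\Ext^*_\GG(B,B(j))$ is zero for $-9\le j\le-1$. It lies in degree $0$ for $j\ge0$ by Bott's theorem, and in degree $21$ for $j\le-10$ by Serre duality. Hence
\begin{equation}\label{eqBX}
\begin{gathered}
\Hom_X(B,B(j))=\Hom_\GG(B,B(j))\,/\,t\cdot\Hom_\GG(B,B(j-1))\quad\text{for all }j,\\
\Ext^{>0}_X(B,B(j))=0\quad\text{for }j\ge-8.
\end{gathered}
\end{equation}
On $P=G(3,W)$, the cohomology of $\Sigma^\mu U^\vee$ is $\Sigma^\mu W^\vee$ in degree $0$ if $\mu_3\ge0$, and is zero if $-3\le\mu_3\le-1$. Write $\mu-m$ for $(\mu_1-m,\mu_2-m,\mu_3-m)$ and put
\[
\nu(\Sigma^\mu U)=\sum_{m=1}^{\mu_3}\dim\Sigma^{\mu-m}\CC^6 .
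\]
We extend $\nu$ additively to direct sums, and to complexes by alternating sums.

\begin{lemm}\label{lemres}
On $\GG$ the sheaf $\OO_P$ has a finite resolution $K_\bullet$ by sums of bundles $\Sigma^\mu U$ with $\mu$ allowed and $0\le\mu_3\le5$, such that:
\begin{enumerate}[i)]
\item if $\Sigma^\mu U$ occurs in $K_i$ and $\mu_3>0$, then $i>2\mu_3$;
\item $\nu(K_\bullet)=-2$.
\end{enumerate}
\end{lemm}

\begin{proof}
The Koszul complex of $P$ has the term $\Sigma^\lambda U\otimes\Sigma^{\lambda'}(V/W)^\vee$ in degree $|\lambda|$, for $4\ge\lambda_1\ge\lambda_2\ge\lambda_3\ge0$. These terms satisfy the inequality of i). Only the weights $330$, $430$, $440$, $441$ are not allowed, and their multiplicities are $10$, $4$, $1$, $4$. The first three have the following left resolutions, where exponents are multiplicities:
\begin{align*}
330&\leftarrow331^{10}\leftarrow332^{45}\leftarrow333^{120}\leftarrow444^{210}\leftarrow544^{120}\leftarrow644^{45}\leftarrow744^{10}\leftarrow844,\\
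430&\leftarrow431^{10}\leftarrow432^{45}\leftarrow433^{120}\leftarrow444^{252}\leftarrow554^{120}\leftarrow654^{45}\leftarrow754^{10}\leftarrow854,\\
440&\leftarrow441^{10}\leftarrow442^{45}\leftarrow443^{120}\leftarrow444^{210}\leftarrow555^{120}\leftarrow655^{45}\leftarrow755^{10}\leftarrow855.
\end{align*}
The first row twisted by $\OO(-1)$ gives a fourth row, which resolves $441$. These are the staircase complexes of \cite{Fon}. To obtain them, take the exact Koszul complex $\bigwedge^\bullet(V^\vee\otimes\ell)$ on the bundle of lines $\ell\subset U$, tensor it by $\Sigma^{\lambda_1,\lambda_2}(U/\ell)\otimes\ell^{\lambda_3}$, and push forward by Bott's theorem.

Substitute these resolutions in the Koszul complex, and resolve also the ten new copies of $441$. All the weights are now allowed. There are no higher Ext groups between bundles of levels in $[-5,0]$, so the resulting iterated cone is an actual complex $K_\bullet$ with these terms.

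Number the terms of each resolution by $e=0,\dots,7$. In the four rows the maximum of $2\mu_3-e$ is $5,5,6,7$. The bundles they replace occur in degrees at least $6,7,8,8$. This proves i).

Let $u$ be the standard representation of $GL_3$. By the Cauchy formulas, the value of $\nu$ on the Koszul complex is the sum over $m\ge1$ of the multiplicities of $(\det u)^{-m}$ in
\[
\Bigl(\sum_i(-1)^i{\textstyle\bigwedge^i}(u^\vee\otimes\CC^4)\Bigr)\cdot\Sym(u\otimes\CC^6)=(\det u)^{-4}\cdot\Sym(u\otimes\CC^2).
\]
So it is $1$. Now dualize one of the four rows, restrict it to $P$ and twist by $\OO(-m)$, with $m$ between $1$ and the largest $\mu_3$ of the row. The Euler characteristic is zero. So the contribution of $m$ to $\nu$ is opposite to the Euler characteristic of the terms with $\mu_3-m\le-4$. Their weights are
\[
(-1,-1,-4),\quad(0,-1,-4),\quad(0,0,-4),\quad(-1,-1,-5),
\]
with Euler characteristics $-1,-6,-15,-6$. Hence $\nu$ takes the values $1$, $6$, $15+6-10=11$ and $1$ on the four rows, the resolved bundle being in degree $0$. Therefore
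\[
\nu(K_\bullet)=1-(10\cdot1-4\cdot6+11-4\cdot1)-10\cdot1=-2.\qedhere
\]
\end{proof}

\subsection{The Ext groups}

\begin{theo}\label{thext}
For $y,z\in Y$ the groups $\Ext^i(E_y,E_z)$ vanish unless $i\in\{0,1,2\}$. Their dimensions are $(0,2,0)$ if $y\ne z$, and $(1,4,1)$ if $y=z$. The Kodaira--Spencer map $T_yY\to\Ext^1(E_y,E_y)$ is an isomorphism.
\end{theo}

\begin{proof}
We construct $E_y$ from a matrix factorization, in the manner of Orlov \cite{Orl}. Let $P=P_y$. For $k\ge0$ there are no higher Ext groups from the terms of $K$ to those of $K(k)$. So homotopy classes of maps $K\to K(k)[n]$ form the group $\Ext^n_\GG(\OO_P,\OO_P(k))$. It is zero for $n<0$, and $t$ acts by zero on $\OO_P$. As in \cite[\S7]{Eis}, we get by induction graded maps $d_k\colon K\to K(k)[1-2k]$, with $d_0$ the differential, such that $d=\sum d_k$ satisfies $d^2=t$ on
\[
\widehat K=\bigoplus_{m\in\ZZ}K(m)[-2m].
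\]
Thus $\widehat K|_X$ is a complex. Its quotient by the subcomplex $m\ge1$ is the Shamash resolution of $\OO_P$ on $X$ \cite[Th~7.2]{Eis}.

Maps cannot decrease the level, so the terms of positive level also form a subcomplex. Let $A_y$ be the quotient, which is bounded above. We have a triangle
\begin{equation}\label{eqtriangle}
N_y\to A_y\to\OO_{P_y},
\end{equation}
where $N_y$ is a bounded complex. It has a term $\Sigma^\mu U(m)$ in cohomological degree $2m-i$ for each summand $\Sigma^\mu U$ of $K_i$ and each $1\le m\le\mu_3$. These terms have levels in $[-4,0]$.

Let $-8\le j\le0$. By \eqref{eqBX}, $\RHom_X(A_y,B(j))$ is computed by the complex of homomorphisms, and this complex is $\Hom_\GG(\widehat K,B(j))/t$. It is acyclic: $d$ is injective on $\Hom_\GG(\widehat K,B(j))$, so $dx=tx'$ implies $x=dx'$. Hence $A_y^\vee\in\Ku(X)$. The derived dual of $\OO_{P}$ on $X$ is $\OO_P(3)[-11]$, so the dual of \eqref{eqtriangle} shows that $A_y^\vee=E_y[-11]$. We obtain
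\[
\Ext^n(E_z,E_y)=\Ext^n(A_y,A_z)=\Ext^n(A_y,\OO_{P_z}).
\]
By Lemma~\ref{lemres}, $\RHom(N_y,\OO_{P_z})$ lies in degrees $i-2m\ge1$ and has Euler characteristic $-2$. So the natural map
\[
\Ext^n_X(\OO_{P_y},\OO_{P_z})\longrightarrow\Ext^n(E_z,E_y)
\]
is bijective for $n\le0$ and injective for $n=1$. This gives the groups of degree $\le0$, and Serre duality gives those of degree $\ge2$. Since $2\dim P<\dim X$, we have $\chi_X(\OO_{P_y},\OO_{P_z})=0$. So $\chi(E_z,E_y)=-2$, which gives $\Ext^1$. Finally the Kodaira--Spencer map is, up to sign, the composition of the injections
\[
T_yY\subset H^0(N_{P/X})\subset\Ext^1_X(\OO_P,\OO_P)\subset\Ext^1(E_y,E_y).\qedhere
\]
\end{proof}

\subsection{A complex on $Y\times Y$}

\begin{nota}
The projection to $\Ku(X)$ can be made in families, so the $E_y$ are the fibers of an object $\cE\in D^b(X\times Y)$. Define
\begin{align*}
\Phi&\colon\Ku(X)\to D^b(Y),&\Phi(A)&=Rp_{Y*}R\cH om(\cE,p_X^*A)[2],\\
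\Psi&\colon D^b(Y)\to\Ku(X),&\Psi(N)&=Rp_{X*}(\cE\otimes p_Y^*N).
\end{align*}
By Serre duality $\Phi$ is left adjoint to $\Psi$, and $\Psi$ is left adjoint to $\Phi[2]$. Put $T=\Phi\Psi$. Then $T(N)=Rp_{1*}(\cK\otimes p_2^*N)$, where $\cK\in D^b(Y\times Y)$ has fiber $\RHom(E_y,E_z)[2]$ at $(y,z)$. We denote cohomology sheaves by $\cH^i$, the diagonal by $\Delta$, and we set
\[
F=\cH^{-1}(\cK),\qquad F_z=\cH^{-1}(\Phi E_z).
\]
\end{nota}

We have $\cK|_{Y\times z}=\Phi E_z$. By Serre duality, exchanging the two factors transforms $\cK$ into $\cK^\vee[2]$. So the derived fibers of $TN$ are
\begin{equation}\label{eqfiber}
(TN)|_y=\RHom(\Phi E_y,N)[2].
\end{equation}

\begin{lemm}\label{lemlocal}
Away from $\Delta$ we have $\cK=F[1]$, with $F$ locally free of rank $2$. Near a point of $\Delta$, the complex $\cK$ is
\[
\OO\longrightarrow\OO^4\longrightarrow\OO
\]
in degrees $-2,-1,0$, and the entries of each map generate the ideal of $\Delta$. The sheaves $F$ and $F_z$ are reflexive, and $F_z$ is singular exactly at $z$. The only other cohomology sheaves are $\cH^0(\cK)=\OO_\Delta$ and $\cH^0(\Phi E_z)=\OO_z$.
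\end{lemm}

\begin{proof}
Theorem~\ref{thext} gives the ranks of a minimal local complex, whose maps vanish on $\Delta$. The derivative of the first map in the normal directions is the Kodaira--Spencer isomorphism, so its entries are equations of $\Delta$. The same holds for the second map by duality. The trace map trivializes the line bundle $\cH^0(\cK)$ on $\Delta$. Finally $F$ is the quotient of a second syzygy of $\OO_\Delta$ by $\OO$. So it has depth $2$ transversally to $\Delta$, and it is reflexive but not locally free. The same argument applies to $F_z$.
\end{proof}

Away from $\Delta$, the restrictions of $F$ to $Y\times z$ and $y\times Y$ are $F_z$ and $F_y^\vee$. We call these subvarieties \emph{slices}.

\section{A vanishing theorem on $Y\times Y$}

\subsection{Chern classes}

Let $\Ht$ be the topological $K$-group of $\Ku(X)$, with the pairing $(x,x')=-\chi(x,x')$. It is a unimodular lattice of rank $24$ with a Hodge structure \cite{Per}, and $v^2=2$. Let $q$ be the Beauville--Bogomolov form of $Y$, and $q^{-1}\in H^2(Y,\QQ)^{\otimes2}$ its inverse. For $x\in\Ht$ we have $\rk\Phi x=-(v,x)$, and we put
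\[
\theta(x)=c_1(\Phi x)-\tfrac12\rk(\Phi x)\,c_1(F_z).
\]
Note that $\theta(v)=0$. The \emph{mixed part} of a class in $H^4(Y\times Y)$ is its K\"unneth component in $H^2\otimes H^2$.

\begin{prop}[cf. \cite{Aka}]\label{propchern}
We have $c_4(\cK[-1])=[\Delta]$. The mixed part $\varphi$ of $c=c_2(F)-c_1(F)^2/4$ is $\pm q^{-1}$. The map $\theta\colon v^\perp\to H^2(Y,\ZZ)$ is an isomorphism of Hodge structures, and $q(\theta x)=\pm(x,x)$ with the same sign.
\end{prop}

The sign is $+$, as we will see in Proposition~\ref{propF}.

\begin{proof}
For a complex as in Lemma~\ref{lemlocal}, Markman's Porteous formula \cite[Lemma~4]{Mar1} gives $c_3(\cK[-1])=0$ and $c_4(\cK[-1])=[\Delta]$. It applies also to all twists of $\cK$ by line bundles. Hence, in degrees $\le8$,
\[
\ch(\cK[-1])\,e^{-c_1(F)/2}=2-c+\tfrac1{12}\bigl(c^2-2[\Delta]\bigr).
\]
This tensor in $H^*(Y)\otimes H^*(Y)$ has rank at most $24$, because $T$ factors through $\Ku(X)$. Write $c=c'\otimes1+\varphi+1\otimes c''$. On $H^0\oplus H^2\oplus H^4$ the tensor is the direct sum of $-\varphi$ and of a block on $H^0\oplus H^4$. Using the entry $2$ of this block as a pivot, we get
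\[
\rk\bigl(\varphi^2-2[\Delta]_{4,4}-4c'\otimes c''\bigr)\le23-\rk\varphi .
\]
Write $\varphi=(f\otimes1)q^{-1}$, with $f$ an endomorphism of $H^2$ of rank $r$. Recall that $H^4=\Sym^2H^2$ has dimension $276$. By the Fujiki relation, $\varphi^2$ acts on it by $xx'\mapsto2f(x)f(x')+q(x,x')\xi$ for a fixed class $\xi$. So
\[
\rk(\Sym^2f-1)\le25-r.
\]
The left side is at least $276-r(r+1)/2$, which forces $r=23$. So $\Sym^2f$ is the identity on a subspace of codimension at most $2$. For each $x\neq0$, we then have $f(x)f(x')=xx'$ for all $x'$ in a space of dimension at least $21$. By unique factorization $f(x)$ is proportional to $x$. Hence $f$ is a scalar, and $f=\pm1$.

Write $[\cE]=\sum e_i\otimes u_i$ with $e_i\in\Ht$ and $u_i\in K_{top}(Y)_\QQ$. Then $[\cK[-1]]=\sum(e_i,e_j)\,u_i^\vee\boxtimes u_j$ and $\Phi x=-\sum(e_i,x)u_i^\vee$. So $\varphi$ is the image by $\theta\otimes\theta$ of the inverse of the pairing of $\Ht$. Since $\theta(v)=0$, the map $\theta$ is an isometry up to sign on $v^\perp_\QQ$. It is integral on $v^\perp$ and both lattices have discriminant $\pm2$, so it is bijective. It respects the Hodge structures because $\cE$ is algebraic.
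\end{proof}

\subsection{A mixed Bogomolov inequality}

\begin{nota}
From now on $H$ is an integral ample class on $Y$. Take the hyperk\"ahler metric with K\"ahler forms $\omega_I,\omega_J,\omega_K$ such that $[\omega_I]=H$. For $\tau\in\{0,1\}$ and $\xi\in H^4(Y\times Y)$ with mixed part $\xi_{2,2}$, put
\[
\langle\xi\rangle_\tau=(q\otimes q)\bigl(\xi_{2,2},\ \omega_I\otimes\omega_I-\tau\,\omega_J\otimes\omega_J\bigr).
\]
So $\langle q^{-1}\rangle_0=q(H)$ and $\langle q^{-1}\rangle_1=0$. Let $G$ be a sheaf of rank $r>0$ on $Y\times Y$ with $c_1(G)=p_1^*D_1+p_2^*D_2$. Set
\[
a(G)=q(D_1,H)/r,\qquad b(G)=q(D_2,H)/r,\qquad e_\tau(G)=\langle\ch_2(G)\rangle_\tau .
\]
A \emph{product polarization} is a class $s_1p_1^*H+s_2p_2^*H$ with $s_1,s_2>0$. Its slope function is proportional to $a/s_1+b/s_2$.
\end{nota}

The number $rab-e_\tau$ vanishes for exterior tensor products. It does not change when $\ch(G)$ is multiplied by the exponential of a rational divisor class.

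\begin{prop}\label{propbog}
Let $G$ be a torsion free sheaf of rank $r$, slope stable for a product polarization.
\begin{enumerate}[i)]
\item We have $e_\tau(G)\le r\,a(G)\,b(G)$. Moreover $\langle Z\rangle_\tau\ge0$ for every effective cycle $Z$ of codimension $2$.
\item Assume that $G$ is reflexive and that $e_1(G)=r\,a(G)\,b(G)$. On every slice which meets the singular set of $G$ in codimension $\ge2$, the reflexive hull of the restriction of $G$ is $H$-polystable.
\end{enumerate}
\end{prop}

\begin{proof}
Up to a positive constant, $\langle\ \rangle_\tau$ is integration against the parallel form
\[
\gamma=p_1^*(*\omega_I)\wedge p_2^*(*\omega_I)-\tau\,p_1^*(*\omega_J)\wedge p_2^*(*\omega_J).
\]
Let $\alpha,\alpha'$ be real $(1,1)$-forms at a point $(y,z)$. Let $\rho,\rho'\in T_y^*Y\otimes T_z^*Y$ be their mixed components, and $\alpha_k=\langle\alpha,p_k^*\omega_I\rangle$. These forms are orthogonal to $p_k^*\omega_J$, and $\rho,\rho'$ are invariant under $I\otimes I$. Expanding in orthonormal bases gives
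\begin{equation}\label{eqpointwise}
\alpha\wedge\alpha'\wedge\gamma=\bigl(\alpha_1\alpha_2'+\alpha_2\alpha_1'-\langle\rho,\rho'\rangle+\tau\langle\rho,(J\otimes J)\rho'\rangle\bigr)\,\mathrm{vol}.
\end{equation}
Take $\alpha=\xi\wedge I\xi$ and $\alpha'=\xi'\wedge I\xi'$, for covectors $\xi=(u,w)$ and $\xi'=(u',w')$. The coefficient in \eqref{eqpointwise} is at least
\[
|u|^2|w'|^2+|u'|^2|w|^2-2\sum_{L\in\{1,I,J,K\}}|\langle Lu,u'\rangle|\,|\langle Lw,w'\rangle| .
\]
This is nonnegative by Cauchy--Schwarz, since $u,Iu,Ju,Ku$ are orthogonal of the same length. So $\gamma$ is nonnegative on complex subspaces of codimension $2$, and $\langle Z\rangle_\tau\ge0$. As $\ch_2(G^{\vee\vee})-\ch_2(G)$ is effective, we may now assume that $G$ is reflexive.

By Bando--Siu \cite{BaS}, a reflexive sheaf is polystable if and only if it has, on its locally free locus, a Hermite--Einstein metric with square integrable curvature. Let $R$ be $\frac{i}{2\pi}$ times the trace free curvature of such a metric on $G$. The integrable form $\frac12\tr(R\wedge R)$ is closed outside a set of complex codimension $\ge3$. So it is a closed current, by the support theorem for flat currents. Its class is $\ch_2(G)-c_1(G)^2/2r$, since removing this set does not change $H^4$. By \eqref{eqpointwise}, $e_\tau-rab$ is a positive multiple of
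\[
\int\Bigl(2\tr(R_1R_2)-|\rho|^2+\tau\langle\rho,(J\otimes J)\rho\rangle\Bigr)\mathrm{vol},
\]
where $R_k=\langle R,p_k^*\omega_I\rangle$ and $\rho$ is the mixed component of $R$. The Hermite--Einstein equation reads $R_1/s_1+R_2/s_2=0$. This proves i).

In case of equality we get $R_1=R_2=0$. The trace of the curvature is harmonic, hence a sum of pullbacks of harmonic forms. So the metric is Hermite--Einstein on each slice. On almost every slice its curvature is square integrable by Fubini, and then the Chern--Weil formula shows that its $L^2$ norm is a topological constant. By Fatou's lemma this norm is finite on every slice as in ii). We conclude by \cite{BaS}.
\end{proof}

\subsection{Stability of $F$}

\begin{prop}\label{propF}
The sign in Proposition~\ref{propchern} is $+$. All the sheaves $F_z$ are $H$-slope stable, and $F$ is stable for all product polarizations.
\end{prop}

\begin{proof}
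We first show that $F$ is stable for $p_1^*H+p_2^*H$. The cohomology sheaves of $\cK|_\Delta$ are $\OO_Y,T_Y,\OO_Y$, so $c_1(F)|_\Delta=0$. We must therefore show that any line bundle $L\subset F$ has negative degree on $\Delta$.

Represent $\cK$ by vector bundles $C^{-2}\to C^{-1}\to C^0$. Let $C$ be the cokernel of the first map, so that $F=\ker(C\to C^0)$, and $T_Y$ is the kernel of $C|_\Delta\to C^0|_\Delta$. By Lemma~\ref{lemlocal},
\[
\mathcal I_\Delta^kC/\mathcal I_\Delta^{k+1}C=(C|_\Delta\otimes\Sym^k\Omega_Y)/\Sym^{k-1}\Omega_Y,
\]
where the inclusion is multiplication by the identity tensor in $T_Y\otimes\Omega_Y$. So the leading term of $L\to F$ along $\Delta$ is a nonzero map
\[
L|_\Delta\longrightarrow(T_Y\otimes\Sym^k\Omega_Y)/\Sym^{k-1}\Omega_Y
\]
for some $k\ge0$. The target comes from a representation of the holonomy group $Sp(2)$, with highest weights $(k+1,0)$ and, if $k\ge1$, $(k,1)$. So it is a sum of stable bundles of slope zero and rank $>1$. Hence $L|_\Delta$ has negative degree.

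Proposition~\ref{propbog} with $\tau=0$ now gives $\langle\varphi\rangle_0\ge0$, so $\varphi=q^{-1}$. For $\tau=1$ we are in the equality case, so every $F_z$ is polystable. It is not a sum of two line bundles, because it is singular. So it is stable. A sheaf which is stable on the general slices of both families is stable for all product polarizations.
\end{proof}

\subsection{The vanishing theorem}

\begin{nota}
For $N\in D^b(Y)$ put
\[
\deg N=q\bigl(c_1(N)-\tfrac12\rk(N)\,c_1(F_z),H\bigr)\in\tfrac12\ZZ,\qquad\mu=\deg/\rk,
\]
so that $\mu(F_z)=0$. Let $\Coh^{\le0}$ be the category of torsion free sheaves with $\mu_{\max}\le0$. Let $\Coh^{>0}$ be the category of sheaves whose nonzero torsion free quotients have positive slope. Tilting at this torsion pair gives a bounded $t$-structure $(D^{\le0},D^{\ge0})$ on $D^b(Y)$. Its heart $\cB$ consists of the complexes with $\cH^{-1}\in\Coh^{\le0}$, $\cH^0\in\Coh^{>0}$ and no other cohomology. A complex is in $D^{\ge0}$ if and only if $\cH^i=0$ for $i\le-2$ and $\cH^{-1}\in\Coh^{\le0}$.
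\end{nota}

\begin{theo}\label{thvanishing}
We have $TN\in D^{\ge0}$ for every coherent sheaf $N$, and $TN\in D^{\ge1}$ for $N\in\Coh^{\le0}$. In particular $T(D^{\ge0})\subset D^{\ge0}$.
\end{theo}

\begin{proof}
\emph{Step 1: arbitrary sheaves.} By \eqref{eqfiber}, $TN$ is a complex of vector bundles in degrees $\ge-2$. The kernel of its first differential on the fiber at $y$ is $\Hom(\OO_y,N)$, which vanishes for all but finitely many $y$. So this differential is injective with torsion free cokernel. Hence $\cH^{-2}(TN)=0$, the sheaf $\cH^{-1}(TN)$ is torsion free, and $\cH^{-1}T$ is a left exact functor on sheaves.

At a general point $y$ the fiber of $\cH^{-1}(TN)$ is $\Hom(F_y,N)$. Fix such a point. By Krull's theorem this space injects in $\Hom(F_y,N/N')$ for some quotient $N/N'$ of finite length supported away from $y$. Then $\cH^{-1}(TN')$ vanishes near $y$, hence everywhere. So $\cH^{-1}(TN)$ embeds in $\cH^{-1}(T(N/N'))$. As $T\OO_z=\Phi E_z$, the latter is an iterated extension of subsheaves of various $F_z$. By Proposition~\ref{propF} it lies in $\Coh^{\le0}$.

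\emph{Step 2: reduction to an extension.} For the second claim we may assume that $N$ is stable. By Step~1 and the triangle $N^{\vee\vee}/N\to N[1]\to N^{\vee\vee}[1]$, we may assume that it is also reflexive. Then $\Ext^{\le1}(\OO_y,N)=0$, and $\Hom(F_y,N)=0$ unless $N\simeq F_y$, which happens for at most one $y$. As in Step~1, we get that $\cH^{-1}(TN)=0$ and that $\cH^0(TN)$ is torsion free. Its general fiber is $\Ext^1(F_y,N)$.

Assume that $\cH^0(TN)$ has a stable subsheaf $N_1$ of positive slope. Let $Y^\circ$ be the locus where $N_1$ is locally free. The map $N_1\to TN$ gives on $(Y^\circ\times Y)\smallsetminus\Delta$ an extension
\begin{equation}\label{eqextension}
0\to M\to G\to F^\vee\to0,\qquad M=N_1^\vee\boxtimes N,
\end{equation}
which does not split on a general slice $y\times Y$. As $N$ is reflexive, it does not even split outside a subset of codimension $2$ of this slice.

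Extend $G$ to a reflexive sheaf on $Y\times Y$. The codimension $2$ components of the removed set are pulled back from the first factor, so they have no mixed part. Hence $e_1$ is additive in \eqref{eqextension}. Multiply all Chern characters by $e^{c_1(F)/2}$. Then $a$, $b$ and $e_1$ vanish on $F^\vee$. From now on write
\[
r=\rk M,\qquad a=a(M)=-\mu(N_1)<0,\qquad b=b(M)=\mu(N)\le0,
\]
so that $e_1(G)=rab$.

The sheaf $M$ is semistable on general slices, hence for all product polarizations. Given such a polarization, take a filtration of $G$ with stable torsion free factors $G_1\subset G,G_2,\dots$ of nonincreasing slopes. These slopes lie between those of $M$ and $F^\vee$. The slope of $G_1$ is larger than that of $M$, so $G_1\to F^\vee$ is not zero. Denote by $r_i,a_i,b_i$ the invariants of $G_i$. Proposition~\ref{propbog} gives
\begin{equation}\label{eqsum}
rab=\sum e_1(G_i)\le\sum r_ia_ib_i .
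\end{equation}

\emph{Step 3: the case $b<0$.} Choose the polarization for which the slope of $G_i$ is a positive multiple of $-x_i$, where $x_i=\frac12(a_i/a+b_i/b)$. Then $0\le x_i\le1$ and $\sum r_ix_i=r$. Moreover
\[
a_ib_i\le ab\,x_i^2\le ab\,x_i .
\]
By \eqref{eqsum} all these inequalities are equalities. Since $x_1<1$, we get $x_1=0$. So $G_1\to F^\vee$ is a nonzero map between stable sheaves of the same slope. It is an isomorphism in codimension $1$, and splits \eqref{eqextension} there. This is a contradiction.

\emph{Step 4: the case $b=0$.} Restriction to general slices shows that $a(G')\le0$ and $b(G')\le0$ for all subsheaves $G'\subset G$. Choose the slope function $b(\cdot)+\epsilon\,a(\cdot)$ with $\epsilon>0$ small. The steps of the filtration have slope $>\epsilon a$, and $b(\cdot)$ takes discrete values on subsheaves of $G$. So all the $b_i$ are zero.

Then \eqref{eqsum} is an equality, and Proposition~\ref{propbog}~ii) applies to the reflexive sheaf $G_1$. On a general slice $y\times Y$ it is polystable of slope zero, and it has a nonzero map to $F_y$. So one of its summands maps isomorphically onto $F_y$. This splits \eqref{eqextension} on the slice, again a contradiction.
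\end{proof}

The inequality with $\tau=0$ gives a complement, which we will use for boundedness.

\begin{lemm}\label{lemgap}
Let $Q$ be a torsion free sheaf on $Y$ with Harder--Narasimhan slopes in $(0,\frac14]$. Then every nonzero subsheaf of $\cH^{-1}(TQ)$ has slope $<-\frac14$.
\end{lemm}

\begin{proof}
By left exactness we may assume that $Q$ is semistable. If the claim fails, Theorem~\ref{thvanishing} gives a semistable subsheaf $N$ with slope in $[-\frac14,0]$. It defines a nonzero map $M=N\boxtimes Q^\vee\to F$. Multiply all Chern characters by $e^{-c_1(F)/2}$. Then $a=a(M)$ and $b=b(M)$ lie in $[-\frac14,0]$, and $e_0(F)=-q(H)$. Let $r=\rk M$.

On a general slice the image of $M$ has slope $\ge-\frac14$. But a nonzero subsheaf of $F_z$ or $F_y^\vee$ has normalized slope $\le-\frac12$, unless it is the whole sheaf in codimension $1$. So $M\to F$ is onto in codimension $1$. By Proposition~\ref{propbog}~i) its kernel $M'$ satisfies $e_0(M')\ge rab+q(H)$.

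Filter $M'$ as above, for the polarization $p_1^*H+p_2^*H$. Let $r_i$, $a-\alpha_i$, $b-\beta_i$ be the invariants of the stable factors. Then
\[
\sum r_i=r-2,\qquad\sum r_i\alpha_i=-2a,\qquad\sum r_i\beta_i=-2b,
\]
and $\alpha_i+\beta_i\ge0$ because $M$ is semistable. Hence $\sum r_i\alpha_i\beta_i\le\frac14\sum r_i(\alpha_i+\beta_i)^2\le(a+b)^2$, and
\[
e_0(M')\le\sum r_i(a-\alpha_i)(b-\beta_i)\le(r+2)ab+(a+b)^2 .
\]
So $q(H)\le2ab+(a+b)^2\le\frac38$, which is absurd.
\end{proof}

\section{Stability conditions on $\Ku(X)$}

\subsection{Descent of the tilted heart}

\begin{lemm}\label{lemsplit}
The unit $\eta\colon\mathrm{id}\to\Psi\Phi$ has a natural retraction. In particular $\Phi$ is faithful.
\end{lemm}

\begin{proof}
Let $\omega$ be a generator of $H^2(\OO_Y)$, seen as a natural map $N\to N[2]$. Let $\varepsilon\colon\Psi\Phi[2]\to\mathrm{id}$ be the counit of the second adjunction. The composition $\lambda=\varepsilon\circ\Psi(\omega)\circ\eta$ comes from a morphism of Fourier--Mukai kernels. So it lies in $HH^0(\Ku(X))=\CC$, and we have to show that it is not zero.

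The second adjunction is the Serre dual of the first. So for $f\in\Ext^2(A,A)$ the Serre traces satisfy
\[
\lambda\,\mathrm{Tr}_A(f)=\mathrm{Tr}_{\Phi A}(\omega\circ\Phi f).
\]
The right side is the product of $\omega$ and $\tr(\Phi f)\in H^2(\OO_Y)$ in $H^4(\OO_Y)\simeq\CC$. As $\omega^2\ne0$, it is enough to find $f$ with $\tr(\Phi f)\neq0$.

Take $A=E_z$, and let $f$ be the product of the Kodaira--Spencer classes of $\xi,\xi'\in T_zY$. Their images by $\Phi$ are the contractions of the Atiyah class of $\cK$ with $\xi$ and $\xi'$. So $\tr(\Phi f)$ is, up to a nonzero constant, the value on $\xi\wedge\xi'$ of the component of $\ch_2(\cK)$ in $H^2(\OO_Y)\otimes H^0(\Omega^2_Y)$. This component is not zero, because $\varphi=q^{-1}$.
\end{proof}

\begin{prop}\label{propheart}
The subcategories $\Phi^{-1}(D^{\le0})$ and $\Phi^{-1}(D^{\ge0})$ form a bounded $t$-structure on $\Ku(X)$. Its heart is $\cA=\Phi^{-1}(\cB)$.
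\end{prop}

\begin{proof}
The orthogonality axiom holds because $\Phi$ is faithful, and boundedness is clear. To construct truncations we use the following form of Beck's theorem \cite[\S3]{Ela}: if the source of a left adjoint functor is idempotent complete and the unit is naturally split, then this source is equivalent to the category of comodules over the associated comonad. By Lemma~\ref{lemsplit}, $\Ku(X)$ is thus the category of $T$-comodules in $D^b(Y)$.

Let $A\in\Ku(X)$, and let $N\to\Phi A\to N'$ be the triangle with $N\in D^{\le0}$ and $N'\in D^{\ge1}$. By Theorem~\ref{thvanishing} we have $T^kN'\in D^{\ge1}$ for all $k\ge0$. So the maps
\[
\Hom(N,T^kN)\longrightarrow\Hom(N,T^k\Phi A)
\]
are bijective. For $k=1$ this shows that the coaction of $\Phi A$ restricts to a map $N\to TN$. The cases $k=0$ and $k=2$ show that it is counital and coassociative. So $N\to\Phi A$ is a map of comodules, and comes from a map $A'\to A$. Its cone is sent to $N'$, and we have the required triangle.
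\end{proof}

\subsection{The central charge}

Let $\Lambda$ be the image of $K_0(\Ku(X))$ in $\Ht$. For a curve $\Gamma\subset Y$ and $x\in v^\perp$, adjunction gives
\begin{equation}\label{eqcurve}
(x,\Psi\OO_\Gamma)=\theta(x)\cdot\Gamma .
\end{equation}
It follows that $\Lambda_\QQ=\QQ v\oplus\theta^{-1}(NS(Y)_\QQ)$, where $\theta^{-1}$ takes values in $v^\perp$. So $\Lambda$ is nondegenerate, with exactly two positive directions, and it is the numerical Grothendieck group. Define
\[
Z_H(A)=\rk\Phi A+i\deg\Phi A=\bigl(-v+i\,\theta^{-1}(H),[A]\bigr).
\]

\begin{theo}\label{thstab}
The pair $\sigma_H=(\cA,Z_H)$ is a stability condition on $\Ku(X)$ in the sense of \cite{Bri}, with the support property for $\Lambda$.
\end{theo}

\begin{proof}
Let $A\in\cA$. Then $\deg\Phi A\ge0$. If this degree is zero, $\cH^0(\Phi A)$ is supported in codimension $\ge2$, and $Z_H(A)=-\rk\cH^{-1}(\Phi A)\le0$. If moreover $Z_H(A)=0$, then $\Phi A$ is a sheaf supported in codimension $\ge2$. In this case $(v,A)=0$ and $\theta(A)=0$, so $[A]=0$ by Proposition~\ref{propchern}. The sheaf $\Phi A$ has then zero Chern character. So it is zero, and $A=0$. Thus $Z_H$ is a stability function.

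Next we show that $\cA$ is noetherian. Let $A_1\subset A_2\subset\dots$ be subobjects of $A$. The numbers $\operatorname{Im}Z_H(A_n)\in\frac12\ZZ$ are nondecreasing and bounded. After dividing by some $A_m$ we may assume that they are zero. The integers $-Z_H(A_n)$ are then bounded by $\rk\cH^{-1}(\Phi A)$, and they increase at each strict inclusion. So the chain stops. A stability function with discrete imaginary part on a noetherian heart has the Harder--Narasimhan property \cite[Prop~4.10]{MS}.

Finally let $w$ be the class of a stable object. Serre duality gives $w^2\ge-2$. Write $w=w_++w_-$, with $w_+$ in the positive plane spanned by $v$ and $\theta^{-1}(H)$, and $w_-$ in its negative definite orthogonal. Then $|w_-^2|\le w_+^2+2$, and $w_+^2$ is comparable to $|Z_H(w)|^2$. As $Z_H(w)$ is a nonzero element of $\ZZ+\frac i2\ZZ$, we get $\|w\|\le C|Z_H(w)|$ for a constant $C$.
\end{proof}

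\subsection{Proper moduli spaces}

We use a theorem of Halpern-Leistner and Robotis \cite{HLR}. Let $\sigma=(\cA,Z)$ be a numerical stability condition with the support property on a smooth and proper category over $\CC$. Assume that for each object $G$ there is a constant $C_G$ such that
\begin{equation}\label{eqmasshom}
\sum_i\dim\Ext^i(G,A)\le C_G\,|Z(A)|\qquad\text{for all semistable }A.
\end{equation}
Then the semistable objects of a given class and phase form an algebraic stack with a proper good moduli space. The masses for two stability conditions in the same connected component have bounded ratio \cite[\S8]{Bri}, so \eqref{eqmasshom} depends only on the component.

\begin{lemm}\label{lemrank}
If $A\in\cA$ is $\sigma_H$-semistable, then $\cH^{-1}(\Phi A)$ and $\cH^0(\Phi A)$ have rank at most $10\,|Z_H(A)|$.
\end{lemm}

\begin{proof}
Let $d=\operatorname{Im}Z_H(A)$. Let $Q$ be the largest torsion free quotient of $\cH^0(\Phi A)$ with slopes $\le\frac14$. Then $\rk\cH^0(\Phi A)\le\rk Q+4d$.

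The map $\Phi A\to Q$ gives a map $A\to\Psi Q$. By Theorem~\ref{thvanishing}, $\Psi Q$ has no cohomology in negative degrees for the heart $\cA$. Let $A'$ be the image of $A$ in its cohomology of degree $0$. Then $\cH^0(\Phi A')$ maps onto $Q$, and $\cH^{-1}(\Phi A')$ embeds in $\cH^{-1}(TQ)$. The sheaf $\cH^{-1}(\Phi A')$ has degree at least $-\operatorname{Im}Z_H(A')\ge-d$. By Lemma~\ref{lemgap} its rank is at most $4d$. Hence
\[
\rk Q\le\operatorname{Re}Z_H(A')+4d .
\]
As $A'$ is a quotient of the semistable object $A$, we have $\operatorname{Re}Z_H(A')\le|Z_H(A)|$. So $\rk\cH^0(\Phi A)\le9|Z_H(A)|$. The two ranks differ by $\operatorname{Re}Z_H(A)$.
\end{proof}

We also need a bound of Le Potier--Simpson type which is linear in the rank.

\begin{lemm}\label{lemsections}
For each $m$ there is a constant $C$ such that $h^0(N)\le C\rk N$ for all torsion free sheaves $N$ on $Y$ with $\mu_{\max}(N)\le m$.
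\end{lemm}

\begin{proof}
Take a finite map $Y\to\PP^4$ given by a multiple of $H$. Pullback preserves semistability, so the direct image of $N$ has bounded maximal slope. We are reduced to the same statement on $\PP^4$, with the usual slope and $m\geq0$.

Where $N$ is locally free, filter $H^0(N)\otimes\OO$ by the kernels of the maps to the bundles of principal parts of $N$. The $k$-th graded piece embeds in $\Sym^k\Omega\otimes N$. So it has slope at most $m-\frac54k$, and its rank $n_k$ is at most $\binom{k+3}3\rk N$. The degrees add up to zero, so $\sum kn_k\le m\sum n_k$. Hence $h^0(N)=\sum n_k\le2\sum_{k\le2m}n_k$.
\end{proof}

\begin{theo}\label{thproper}
The stability condition $\sigma_H$ satisfies \eqref{eqmasshom}. So all stability conditions in its connected component have proper good moduli spaces.
\end{theo}

\begin{proof}
The objects $G$ satisfying \eqref{eqmasshom} form a thick subcategory. The line bundles $L=\OO_Y(-kH)$ with $k\gg0$ generate $D^b(Y)$ as a thick subcategory. By Lemma~\ref{lemsplit} it is enough to treat $G=\Psi L[3]$.

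By Lemma~\ref{lemlocal}, duality and Serre vanishing, there is a triangle
\[
L[1]\to\Phi G\to Q_k
\]
with $Q_k$ a vector bundle; its fiber at $y$ is $H^0(F_y\otimes L^{-1})^\vee$. So $\Phi G\in D^{\ge0}$. Moreover $\Hom(G,A)=\Hom(L[1],\Phi A)$ for every $A$, and this vanishes when $\Phi A\in D^{\ge1}$. Hence $G\in\cA$.

Let $A\in\cA$ be semistable. Then $\Ext^i(G,A)=0$ unless $0\le i\le2$. First we have
\[
\Hom(G,A)=H^0\bigl(\cH^{-1}(\Phi A)\otimes L^{-1}\bigr).
\]
Next, $\Hom(\Phi A,L[1])=\Hom(A,G[-2])=0$. As $\Phi$ is faithful, the triangle gives an injection
\[
\Ext^2(G,A)^\vee=\Hom(A,G)\subset\Hom\bigl(\cH^0(\Phi A),Q_k\bigr).
\]
Embed $Q_k$ in a fixed sum of line bundles. The duals of the sheaves in $\Coh^{>0}$ have bounded maximal slope. So Lemmas~\ref{lemrank} and \ref{lemsections} bound the dimensions of $\Hom(G,A)$ and $\Ext^2(G,A)$ by a constant times $|Z_H(A)|$. The support property gives such a bound for $|\chi(G,A)|$, hence also for $\Ext^1(G,A)$.
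\end{proof}

\subsection{The Debarre--Voisin fourfold as a moduli space}

\begin{theo}\label{thDV}
The objects $E_y$ are $\sigma_H$-stable of phase $1$. The family $\cE$ identifies $Y$ with the moduli space of $\sigma_H$-semistable objects of class $v$ and phase $1$.
\end{theo}

\begin{proof}
By Lemma~\ref{lemlocal} and Proposition~\ref{propF} we have $E_y\in\cA$ and $Z_H(E_y)=-2$. A subobject $A$ has $\operatorname{Im}Z_H(A)=0$, so $\cH^{-1}(\Phi A)$ is a subsheaf of degree zero of the stable sheaf $F_y$. Its rank is $0$ or $2$. So $Z_H$ vanishes on $A$ or on $E_y/A$, and $E_y$ is stable.

Let $A\in\cA$ have class $v$. A nonzero map $E_y\to A$ or $A\to E_y$ is an isomorphism, since $E_y$ is simple in $\cA$ and the central charges agree. Suppose that $A$ is none of the $E_y$. Then $\Ext^i(E_y,A)=0$ for all $y$ and all $i\neq1$, so $\Phi A[-1]$ is a vector bundle of rank $2$. But it has the Chern classes of $\Phi E_z[-1]$, whose $c_4$ is the class of a point by Proposition~\ref{propchern}. This is impossible.

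So the classifying map from $Y$ is bijective. The moduli space is smooth at stable points, with tangent space $\Ext^1$ \cite[Th~1.4]{Per}. By Theorem~\ref{thext} the map is \'etale, hence an isomorphism.
\end{proof}

\section{K3 surfaces from trivectors}

\subsection{Isotropic classes}

The following argument goes back to Mukai; see \cite{BLMNPS} for cubic fourfolds.

\begin{lemm}\label{lemisotropic}
Assume that a stability condition in the component of some $\sigma_H$ has a stable object whose class $w$ satisfies $w^2=0$. Then there is a Fourier--Mukai equivalence $\Ku(X)\simeq D^b(S,\alpha)$ with a twisted K3 surface.
\end{lemm}

\begin{proof}
Stability of a given object is an open condition. So we may assume that $Z(w')\in\mathbb R\,Z(w)$ only for $w'\in\QQ w$. Replace the object by a stable one of the same phase and of minimal mass. Then all semistable objects of class $w$ are stable. By Theorem~\ref{thproper} and \cite[Th~1.4]{Per}, their moduli space is smooth and proper of dimension $2$, hence projective.

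Let $S$ be a connected component. It carries a universal family twisted by a Brauer class. Its members are simple, and they are pairwise orthogonal because $w^2=0$. By the Bondal--Orlov criterion the family gives a fully faithful functor $D^b(S,\alpha)\to\Ku(X)$. A Calabi--Yau category with $HH^0=\CC$ has no nontrivial semiorthogonal decomposition \cite[Prop~5.1]{Kuz}, so this is an equivalence. The Serre functor and the Hochschild homology show that $S$ is a K3 surface.
\end{proof}

\subsection{Divisorial contractions}

Recall that inside the positive cone, the facets of the nef cone of $Y$ are orthogonal to classes of square $-2$ or $-10$. Those of the first kind correspond to the divisorial contractions of relative Picard number one. Moreover no class of square $-2$ is orthogonal to an ample class (see \cite{Deb}).

\begin{theo}\label{thK3}
Assume that $Y$ has a divisorial contraction of relative Picard number one. Then $\Ku(X)$ is the derived category of a twisted K3 surface. If moreover $Y$ is a moduli space of stable sheaves on a twisted K3 surface $(S,\beta)$, then $\Ku(X)\simeq D^b(S,\beta)$.
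\end{theo}

\begin{proof}
Let $\delta$ be a class of square $-2$ orthogonal to the corresponding facet, and $s=\theta^{-1}(\delta)$. For a real class $L\in NS(Y)_{\mathbb R}$ write $Z_L=(-v+i\theta^{-1}(L),\cdot)$. Choose $L_0$ very general in the facet, so that $q(L_0)>0$ and $L_0^\perp\cap NS(Y)=\ZZ\delta$.

The kernel of $Z_{L_0}$ is negative definite. So in a small ball $\mathcal U\subset\Hom(\Lambda,\CC)$ around $Z_{L_0}$, only finitely many $w\in\Lambda$ with $w^2\ge-2$ satisfy $Z(w)\in[-2,0]$ for some $Z\in\mathcal U$. After shrinking $\mathcal U$, they all satisfy $Z_{L_0}(w)\in[-2,0]$. This means that $w\in\QQ v+\QQ s$ and $0\le(v,w)\le2$. By integrality, the nonzero ones are in the list
\begin{equation}\label{eqlist}
\pm s,\qquad v,\qquad\tfrac12(v\pm s),\qquad v\pm s.
\end{equation}
The last four classes are isotropic.

Take near $L_0$ a rational ample class $H$ and a class $H'$ which is not nef. Rescaling the imaginary part defines $\sigma_H$ for rational $H$. Join $Z_H$ to $Z_{H'}$ by a path in $\mathcal U$ along which $Z(v)=-2$ and $Z(s)\ne0$. By \eqref{eqlist}, the kernel of $Z$ is negative definite and contains no class of square $-2$ along this path. Over the set of such central charges, the stability manifold of a $2$-Calabi--Yau category is a covering space \cite[Cor~1.3]{Bay}. So the path lifts, starting at $\sigma_H$.

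Suppose that all the $E_y$ remain stable along the path. The positivity lemma (\cite{BM}, \cite[\S21]{BLMNPS}) says that a family of semistable objects of the same phase satisfies $\operatorname{Im}\bigl(-Z(\Psi\OO_\Gamma)/Z(v)\bigr)\ge0$ for every curve $\Gamma$. At the end of the path this gives $H'\cdot\Gamma\ge0$ by \eqref{eqcurve}, contrary to the choice of $H'$.

So some $E_y$ becomes strictly semistable. Its stable factors have classes in \eqref{eqlist}, different from $v$ and with sum $v$. They cannot all be $\pm s$. Hence one of them is isotropic, and Lemma~\ref{lemisotropic} gives $\Ku(X)\simeq D^b(S_0,\alpha)$.

Now let $Y$ be a moduli space on $(S,\beta)$ with Mukai vector $v'$. By \cite{Yos} and Propositions~\ref{propchern} and \ref{propF}, there are Hodge isometries $v^\perp\simeq H^2(Y,\ZZ)\simeq v'^\perp$. The discriminant group has order $2$. So their composition has two extensions to Hodge isometries
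\[
\Ht(S_0,\alpha)\simeq\Ht\longrightarrow\Ht(S,\beta),
\]
sending $v$ to $v'$ and to $-v'$. One of them preserves the orientation of the four positive directions. Such an isometry comes from an equivalence $D^b(S_0,\alpha)\simeq D^b(S,\beta)$ by \cite{HS}.
\end{proof}

\subsection{Genus sixteen and discriminant twenty-four}

\begin{coro}\label{cor16}
If $DV(t)\simeq\Hilb^2(S)$ for a K3 surface $S$, then $\Ku(X_t)\simeq D^b(S)$. If $(S,h)$ is a general K3 surface of genus $16$, the two trivectors of \cite{Han} satisfy
\[
\Ku(X_{t_1})\simeq D^b(S)\simeq\Ku(X_{t_2}).
\]
For $S$ very general they are not isomorphic, so the K3 category does not determine the trivector.
\end{coro}

\begin{proof}
The first claim is Theorem~\ref{thK3} for the Hilbert--Chow morphism. Let $S'=M_S(3,h,5)$ be the Fourier--Mukai partner of $S$. Meng \cite{Meng} proved that $DV(t_1)\simeq\Hilb^2(S)$, and that $t_2$ is the trivector $t_1$ of $S'$. So $\Ku(X_{t_2})\simeq D^b(S')\simeq D^b(S)$.

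For $S$ very general, the nef cone of $\Hilb^2(S)$ is bounded by $\delta^\perp$ and $(h-4\delta)^\perp$, where $2\delta$ is the Hilbert--Chow divisor \cite[\S3]{DHOV}. Among these two classes only $\delta$ has divisibility $2$, and its orthogonal in $H^2$ is $H^2(S,\ZZ)$. So $\Hilb^2(S)$ determines $S$ by the Torelli theorem. But $S\not\simeq S'$ \cite{Meng}.
\end{proof}

Benedetti and Song consider the divisor of trivectors such that $t(V_1,V_6,V)=0$ for some flag $V_1\subset V_6$. For a very general one, they construct a twisted K3 surface $(S,\beta)$ of degree $6$ and prove that $Y$ is a moduli space of stable sheaves on it \cite[Th~5.19]{BS}.

\begin{coro}\label{cor24}
For a very general trivector in this divisor, $\Ku(X)\simeq D^b(S,\beta)$.
\end{coro}

\begin{proof}
The lattice $NS(Y)$ has Gram matrix $\left(\begin{smallmatrix}22&2\\2&-2\end{smallmatrix}\right)$ \cite[\S5]{BS}, so it is $\langle24\rangle\oplus\langle-2\rangle$. It represents $-2$, and reduction modulo $3$ shows that it does not represent $-10$. So the nef cone has a facet of the first kind, and Theorem~\ref{thK3} applies.
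\end{proof}

\begin{rema}
We have worked with one trivector at a time. We do not prove that the $\sigma_H$ form a stability condition over the space of smooth trivectors, in the sense of \cite{BLMNPS}. As for cubic fourfolds, this should give the nonemptiness of the other moduli spaces, and allow one to replace the hypothesis of Theorem~\ref{thK3} by the existence of a nonzero isotropic class in $\Lambda$.
\end{rema}

\end{document}
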